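\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}[1]{\mathbb{E}\left[#1\right]}
\newcommand{\Prob}[1]{\mathbf{P}\left(#1\right)}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\bo}{\mathrm{O}}
\newcommand{\Tr}{\mathcal{T}}

\begin{document}

\title{\bf A $9n/4$ lower bound for deterministic median selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study deterministic algorithms that select the median of $n$ keys, and count key comparisons in the worst case. We show that every such algorithm needs at least $9n/4-\bo(\sqrt n\log n)$ comparisons. The best previous lower bound, proved by Dor and Zwick in 1996, is $(2+\varepsilon)n$ with $\varepsilon$ about $2^{-80}$. Our proof uses a randomized adversary that hides a partition of the keys into small and large ones. The posterior distribution of this partition satisfies the FKG inequality, which limits the information that one comparison can reveal. We also obtain improved bounds for all ranks between $n/5$ and $4n/5$, and extend the bounds to approximate selection.
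\end{abstract}

\section{Introduction}

A selection algorithm is given $n$ distinct keys from an ordered set together with a rank $1\le k\le n$, and has to return the $k$-th smallest key. Its only access to the keys is to compare two of them. We identify the keys with the elements of $[n]:=\{1,\ldots,n\}$ and the input with a linear order on $[n]$. A deterministic algorithm is then a finite binary decision tree. We write $V_k(n)$ for the least number of comparisons with which a deterministic algorithm can select the key of rank $k$ on every input. The case $k=\lceil n/2\rceil$ is the median problem.

For randomized algorithms the leading constants are known. The algorithm of Floyd and Rivest \cite{FR75} finds the median with $3n/2+o(n)$ comparisons on average, which is optimal by a result of Cunto and Munro \cite{CM89}. Hoare's simpler FIND algorithm \cite{Ho61} uses $2n+o(n)$ comparisons, uniformly in the rank, when its pivots are medians of random samples of suitably growing size. Sulzbach, Neininger and Drmota \cite{SND} identified the Gaussian process that describes the fluctuations around $2n$ of these optimal versions of FIND.

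How close a deterministic algorithm can come to this performance has been open since Blum, Floyd, Pratt, Rivest and Tarjan \cite{BFPRT} showed that $V_k(n)=\bo(n)$. The best known bounds for the median are
\begin{align}\label{known}
(2+\varepsilon)n-o(n)\le V_{\lceil n/2\rceil}(n)\le 2.95\,n+o(n).
\end{align}
Both are due to Dor and Zwick \cite{DZ99,DZ01}, and $\varepsilon$ is usually quoted as $2^{-80}$, see, e.g., \cite{Du19}. Our main result is the following.

\begin{thm}\label{thm_median}
As $n\to\infty$, we have
\begin{align*}
V_{\lceil n/2\rceil}(n)\ge \frac94\,n-\bo(\sqrt n\log n).
\end{align*}
\end{thm}

Throughout, $\log$ is the logarithm to base $2$, and $h(r):=-r\log r-(1-r)\log(1-r)$ is the binary entropy function, with $0\log 0:=0$. For $r\in[0,1]$ let
\begin{align}\label{def_phi}
\varphi(r):=\min\left\{2r,\ \frac34,\ 2(1-r)\right\},\qquad \gamma(r):=3h(r)-\varphi(r).
\end{align}
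Note that $\gamma(1/2)=9/4$. For a general rank we have an explicit bound.

\begin{thm}\label{thm_rank}
For all $1\le k\le n$, we have
\begin{align*}
V_k(n)\ge \gamma(k/n)\,n-\frac32\sqrt n\,\log\left(2e\sqrt n\right).
\end{align*}
\end{thm}

Both theorems follow from a bound for an easier task, in which the algorithm only has to separate the small keys from the large ones approximately. Let $S_k$ be the set of the $k$ smallest keys of the input, and let $\triangle$ denote symmetric difference.

\begin{thm}\label{thm_approx}
Let $1\le k\le n$ and $m\ge0$, and assume that $\delta:=m/n+1/(2\sqrt n)\le 1/2$. Consider a deterministic algorithm that, on every input, returns a set $B\subseteq[n]$ with $|B\,\triangle\, S_k|\le m$. Then on some input it makes at least
\begin{align*}
\big(\gamma(k/n)-3h(\delta)\big)\,n
\end{align*}
comparisons. The same holds for a deterministic algorithm that, on every input, returns a key whose rank differs from $k$ by at most $m/3$.
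\end{thm}

In particular, a deterministic algorithm needs $(9/4-o(1))n$ comparisons even to find some key of rank $n/2+o(n)$.

The first linear upper bound for the median was $5.43n$ in \cite{BFPRT}. Sch\"onhage, Paterson and Pippenger \cite{SPP76} reduced it to $3n+o(n)$, and the upper bound in (\ref{known}) refines their method. Upper bounds for other ranks are given in \cite{DZ96}. For exact values at small $n$ we refer to Cremer \cite{Cr26} and the references there.

Early lower bounds came from deterministic adversaries. They had leading terms $3n/2$ in \cite{BFPRT} and $7n/4$ in Pratt and Yao \cite{PY73}. Bent and John \cite{BJ85}, building on the leaf counting method of Fussenegger and Gabow \cite{FG79}, proved that
\begin{align}\label{bentjohn}
V_k(n)\ge \big(1+h(k/n)\big)\,n-o(n),
\end{align}
which is $2n-o(n)$ for the median. Dor, H{\aa}stad, Ulfberg and Zwick \cite{DHUZ} recast this proof in terms of a weight function. They obtained $2.01n$ for algorithms that begin by comparing $\lfloor n/2\rfloor$ disjoint pairs. The lower bound in (\ref{known}) removes this restriction, at the price of the much smaller constant. Theorem \ref{thm_rank} improves on (\ref{bentjohn}) throughout the range $1/5\le k/n\le 4/5$, see Section \ref{sec_ranks}.

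Paterson \cite{Pa96} proposed to measure the progress of an algorithm by the number of partitions of the keys into a lower and an upper part that are compatible with the comparisons made. He conjectured that the true constant for the median is $\log_{4/3}2=2.409\ldots$. Theorem \ref{thm_median} covers about three fifths of the distance from $2$ to this value. It does not settle the conjecture.

Our proof can be summarized as follows. The adversary secretly gives each key an independent random mark, $0$ for small or $1$ for large. Comparisons between keys with different marks are answered according to the marks, and all others by tossing a suitably biased coin. An algorithm that finds the median must learn almost all of the $n$ bits hidden in the marks. Given the answers, the marks are always positively correlated, and this implies that a comparison reveals at most half a bit. This already gives $2n$. Moreover, a comparison reveals half a bit only if both keys are marked $1$ with conditional probability $1/2$, and afterwards these probabilities are $1/4$ and $3/4$. Thus the most informative comparisons use up the keys needed to make them. A potential that combines the entropy with the function $\varphi$ turns this observation into the constant $9/4$.

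The idea of following all compatible partitions, while leaving both outcomes open for a comparison within a part, is taken from \cite{FG79,BJ85,DHUZ,Pa96}. The FKG inequality \cite{FKG} has long been used in the study of partial orders, see Shepp \cite{Sh80}. The hints in Section \ref{sec_con} are an instance of the splitting of a posterior probability from games with incomplete information, see Aumann and Maschler \cite{AM95}. The new ingredients are the potential and the use of a posterior distribution under independent marks. In this setting the two parts have nearly the right sizes automatically. Imposing the sizes as a constraint would destroy the positive correlation.

\bigskip
{\bf Plan of the paper.}
Section \ref{sec_con} constructs the adversary, and Section \ref{sec_char} establishes the positive correlation of the marks. Section \ref{sec_ana} analyzes the potential and proves Theorems \ref{thm_median}--\ref{thm_approx}. Section \ref{sec_further} discusses the origin of the constants and compares Theorem \ref{thm_rank} with (\ref{bentjohn}). The Appendix proves Lemma \ref{lem_key}, an elementary inequality in four real variables.

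\section{Construction and characterization of the adversary}

In this and the next section we fix $n$, $k$ and a deterministic algorithm. We assume that the algorithm never makes a comparison whose outcome follows from earlier answers by transitivity. Such comparisons can be removed from the decision tree without changing any output.

\subsection{Construction}\label{sec_con}

The adversary first draws a vector $\sigma=(\sigma_1,\ldots,\sigma_n)\in\{0,1\}^n$ of independent \emph{marks} with
\begin{align*}
\Prob{\sigma_v=0}=\frac kn,\qquad v\in[n].
\end{align*}
The marks never change. We set $L:=\{v\in[n]:\sigma_v=0\}$.

Each comparison of the algorithm starts a \emph{round}, in which the adversary produces three \emph{messages}: one answer followed by two hints. The algorithm receives only the answers. The sequence of all messages produced so far is the \emph{transcript}, and the conditional distribution of $\sigma$ given the transcript is the \emph{current posterior}. For a distribution $\mu$ on $\{0,1\}^n$ we write
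\begin{align*}
p_v(\mu):=\mu(\sigma_v=1),\qquad v\in[n].
\end{align*}
The messages are defined recursively as follows, using fresh randomness each time.

\medskip
{\bf The answer.} Suppose that the algorithm compares $x$ and $y$, and let $\mu$ be the current posterior. Put
\begin{align}\label{def_lust}
\begin{aligned}
\ell&:=\mu(\sigma_x=0,\sigma_y=0), &\qquad s&:=\mu(\sigma_x=0,\sigma_y=1),\\
t&:=\mu(\sigma_x=1,\sigma_y=0), & u&:=\mu(\sigma_x=1,\sigma_y=1).
\end{aligned}
\end{align}
Let $\beta:=s/(s+t)$, with $\beta:=1/2$ if $s+t=0$. The adversary declares one of the two keys, the \emph{winner}, to be larger than the other, the \emph{loser}. If $\sigma_x\ne\sigma_y$, the key with mark $1$ wins. If $\sigma_x=\sigma_y$, then $y$ wins with probability $\beta$ and $x$ wins with probability $1-\beta$.

\medskip
{\bf The hints.} After the answer, the adversary gives a hint about the winner and then a hint about the loser. To define a hint about a key $v$, let $\mu$ be the posterior at that moment and let $p:=p_v(\mu)$. The hint is an empty message unless $p$ lies in one of the intervals
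\begin{align}\label{intervals}
\left(\frac{13}{40},\frac{17}{40}\right),\qquad \left(\frac{23}{40},\frac{27}{40}\right).
\end{align}
If $p$ lies in such an interval $(a,b)$, write $p=(1-\lambda)a+\lambda b$ with $0<\lambda<1$. The hint is then one of the numbers $a$ and $b$. It equals $b$ with probability
\begin{align*}
\frac{\lambda b}{p}\quad\text{if }\sigma_v=1,\qquad\qquad \frac{\lambda(1-b)}{1-p}\quad\text{if }\sigma_v=0.
\end{align*}
Both numbers lie in $[0,1]$. Under $\mu$ the hint equals $b$ with probability $\lambda$. By Bayes' rule, the posterior probability of $\sigma_v=1$ after the hint is equal to the hint itself.

\medskip
Let $T$ be the number of rounds until the algorithm stops. The answers always correspond to an actual input.

\begin{lem}\label{lem_cons}
For every run of the adversary there is a linear order on $[n]$ that agrees with all answers and in which $L$ is an initial segment. On this input the algorithm makes exactly $T$ comparisons and produces the same output as in the run.
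\end{lem}
\begin{proof}
By induction, the answers generate a partial order $\prec$ on $[n]$. Indeed, each comparison involves two keys that are incomparable so far, so neither outcome creates a cycle. The mark of a winner is at least the mark of the loser. Hence $v\prec v'$ implies $\sigma_v\le\sigma_{v'}$. List first $L$ and then $[n]\setminus L$, each in an order that extends the restriction of $\prec$. The resulting linear order extends $\prec$. Since the algorithm is deterministic, this input leads it along the same path of its decision tree.
\end{proof}

Consequently, the worst-case number of comparisons is at least $\E{T}$. The distribution of the input in Lemma \ref{lem_cons} depends on the algorithm. For this reason our bounds do not conflict with the average-case result in \cite{FR75}.

\subsection{Characterization of the posteriors}\label{sec_char}

A function $f:\{0,1\}^n\to[0,\infty)$ is called \emph{log-supermodular} if
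\begin{align}\label{lsm}
f(\tau)f(\tau')\le f(\tau\wedge\tau')f(\tau\vee\tau')\qquad\text{for all }\tau,\tau'\in\{0,1\}^n,
\end{align}
where $\wedge$ and $\vee$ denote the coordinatewise minimum and maximum. The FKG inequality states that, under a probability distribution on $\{0,1\}^n$ with log-supermodular weights, any two coordinatewise non-decreasing functions have non-negative covariance. The weights are allowed to vanish. See \cite{FKG} or \cite[Chapter 6]{AS}.

\begin{lem}\label{lem_lsm}
Given any transcript of positive probability, the current posterior is log-supermodular.
\end{lem}
\begin{proof}
Fix the transcript. The keys and the parameters used for each message are determined by the earlier messages, so they are fixed as well. By Bayes' rule, the posterior weight of $\tau\in\{0,1\}^n$ is proportional to $\prod_v\Prob{\sigma_v=\tau_v}$ times one factor for each message. This factor is the probability that the rules of Section \ref{sec_con}, with these parameters, produce the message when the marks are $\tau$. Products of log-supermodular functions are log-supermodular, so it suffices to check each factor.

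The factors coming from the prior and from the hints depend on at most one coordinate. They satisfy (\ref{lsm}) with equality. The factor of an answer in which $y$ wins against $x$ depends only on $(\tau_x,\tau_y)$ and vanishes at $(1,0)$. If the pairs $(\tau_x,\tau_y)$ and $(\tau'_x,\tau'_y)$ are comparable in $\{0,1\}^2$, then (\ref{lsm}) holds with equality. Otherwise one of the pairs is $(1,0)$, and the left hand side of (\ref{lsm}) is zero. The case where $x$ wins is symmetric.
\end{proof}

\begin{cor}\label{cor_fkg}
In every round, the probabilities in (\ref{def_lust}) satisfy $st\le \ell u$.
\end{cor}
\begin{proof}
The covariance of $\sigma_x$ and $\sigma_y$ under $\mu$ is $u-(u+t)(u+s)=\ell u-st$. It is non-negative by Lemma \ref{lem_lsm} and the FKG inequality.
\end{proof}

\section{Analysis of the potential}\label{sec_ana}

We define the potential in Section \ref{sec_pre} and compute the effect of single messages in Section \ref{sec_msg}. In Section \ref{sec_proofs} we show that the potential loses at most $1$ per round in expectation, and that its expectation is small when the algorithm stops.

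\subsection{Preliminaries}\label{sec_pre}

Let $H$ denote Shannon entropy in bits. The potential of a distribution $\mu$ on $\{0,1\}^n$ is
\begin{align*}
\Phi(\mu):=3H(\mu)-\sum_{v=1}^n\varphi(p_v(\mu)).
\end{align*}
The function $\varphi$ from (\ref{def_phi}) is non-negative and concave, and $\varphi(r)=\varphi(1-r)$.

Let $\Tr_j$ be the transcript after $\min\{j,T\}$ rounds, and let $\mu_j$ be the conditional distribution of $\sigma$ given $\Tr_j$. Since the marks are independent under $\mu_0$, we have
\begin{align}\label{phi_start}
\Phi(\mu_0)=\gamma(k/n)\,n.
\end{align}

We use two standard facts. Suppose that the current posterior is $\mu$ and that the next message $M$ changes it to $\mu'$. All expectations and entropies are taken conditionally on the transcript before $M$. First, the \emph{information} of the message is
\begin{align}\label{info}
H(\mu)-\E{H(\mu')}=H(M)-H(M\mid\sigma).
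\end{align}
Second, $\E{p_v(\mu')}=p_v(\mu)$ for every key $v$. Hence Jensen's inequality gives
\begin{align}\label{jensen}
\E{f(p_v(\mu'))}\le f(p_v(\mu))\qquad\text{for every concave }f:[0,1]\to\mathbb R.
\end{align}
Because of (\ref{jensen}), we never need to know how a message affects the keys that are not being compared.

\subsection{The effect of answers and hints}\label{sec_msg}

For $s,t\ge0$ let
\begin{align*}
J(s,t):=(s+t)\,h\left(\frac{s}{s+t}\right),\qquad J(0,0):=0.
\end{align*}

\begin{lem}\label{lem_answer}
In the notation of (\ref{def_lust}), the information of the answer is $J(s,t)$. Given either answer of positive probability, the loser has mark $1$ with probability $u$ and the winner has mark $0$ with probability $\ell$.
\end{lem}
\begin{proof}
We have $s=\beta(s+t)$. Hence $y$ wins with probability $s+\beta(\ell+u)=\beta$, and the answer has entropy $h(\beta)$. Given $\sigma$, it has entropy $h(\beta)$ if $\sigma_x=\sigma_y$ and entropy $0$ otherwise. By (\ref{info}) its information is $(1-\ell-u)h(\beta)=J(s,t)$.

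The key $y$ wins with probability $\beta$ also on each of the events $\{\sigma_x=\sigma_y=1\}$ and $\{\sigma_x=\sigma_y=0\}$. So each of these events is independent of the answer. The first is the event that the loser has mark $1$, and the second is the event that the winner has mark $0$.
\end{proof}

The purpose of the hints is to cut off the two corners of $\varphi$. Define
\begin{align*}
\psi(r):=\min\left\{2r,\ r+\frac7{20},\ \frac34\right\},\qquad r\in[0,1].
\end{align*}
This function is concave and non-decreasing.

\begin{lem}\label{lem_hint}
Suppose that a hint about $v$ changes the posterior from $\mu$ to $\mu'$. Let $I$ be its information, and put $p:=p_v(\mu)$ and $p':=p_v(\mu')$. Then
\begin{align*}
3I+\E{\varphi(p')}\le\min\{\psi(p),\psi(1-p)\}.
\end{align*}
\end{lem}
\begin{proof}
The hint depends on $\sigma$ only through $\sigma_v$, so $I=h(p)-\E{h(p')}$. The functions $h$ and $\varphi$ and the pair of intervals (\ref{intervals}) are symmetric about $1/2$. We may therefore assume that $p\le1/2$. Then
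\begin{align*}
\psi(1-p)\ge\psi(p)=\min\left\{\varphi(p),\ p+\frac7{20}\right\}.
\end{align*}
If $p\notin(13/40,17/40)$, the hint is empty and $\varphi(p)\le p+7/20$, so the claim holds.

Otherwise write $p=3/8+\eta$ with $|\eta|<1/20$. The variable $p'$ takes the values $3/8\pm1/20$ and has mean $p$, so $\Var(p')=1/400-\eta^2$. For $r\in[13/40,17/40]$ we have
\begin{align*}
-3h''(r)=\frac{3}{r(1-r)\ln2}\le\frac{4800}{351\ln 2}<20.
\end{align*}
Thus $r\mapsto3h(r)+10r^2$ is convex on this interval, and Jensen's inequality gives
\begin{align*}
3I\le10\,\Var(p')=\frac1{40}-10\eta^2.
\end{align*}
At both possible values of $p'$ we have $\varphi(p')=p'+13/40$. Hence
\begin{align*}
3I+\E{\varphi(p')}\le p+\frac7{20}-10\eta^2=\varphi(p)-10\left(|\eta|-\frac1{20}\right)^2,
\end{align*}
where we used $\varphi(p)=p+3/8-|\eta|$. This is at most $p+7/20$ and at most $\varphi(p)$.
\end{proof}

The next lemma is the place where the positive correlation enters. Its proof is given in the Appendix.

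\begin{lem}\label{lem_key}
Let $\ell,u,s,t\ge0$ satisfy $\ell+u+s+t=1$ and $st\le\ell u$. Then
\begin{align}\label{key}
3J(s,t)+\psi(\ell)+\psi(u)-\varphi(u+t)-\varphi(u+s)\le1.
\end{align}
\end{lem}

\subsection{Proof of Theorems \ref{thm_median}, \ref{thm_rank} and \ref{thm_approx}}\label{sec_proofs}

The theorems rest on two propositions.

\begin{prop}\label{prop_drift}
For all $j\ge0$, we have $\E{\Phi(\mu_j)-\Phi(\mu_{j+1})}\le\Prob{T>j}$.
\end{prop}

\begin{prop}\label{prop_end}
Let $m$ and $\delta\le1/2$ be as in Theorem \ref{thm_approx}. If the algorithm returns a set $B$ with $|B\,\triangle\,S_k|\le m$ on every input, then $\E{H(\mu_T)}\le h(\delta)\,n$.
\end{prop}

The variable $T$ is bounded by the depth of the decision tree. Summing Proposition \ref{prop_drift} over $j$, and using (\ref{phi_start}), $\varphi\ge0$ and Proposition \ref{prop_end}, we obtain
\begin{align}\label{main}
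\E{T}\ge\Phi(\mu_0)-\E{\Phi(\mu_T)}\ge\big(\gamma(k/n)-3h(\delta)\big)\,n.
\end{align}
We first prove the propositions and then deduce the theorems from (\ref{main}).

\begin{proof}[Proof of Proposition \ref{prop_drift}]
The event $\{T>j\}$ is determined by $\Tr_j$, and on its complement we have $\mu_{j+1}=\mu_j$. So we condition on a value of $\Tr_j$ with $T>j$ and show that the expected loss of potential is at most $1$. Write $\mu:=\mu_j$. Let $x$ and $y$ be the keys compared next, and let $\ell,u,s,t$ be as in (\ref{def_lust}). Then
\begin{align*}
p_x(\mu)=u+t,\qquad p_y(\mu)=u+s.
\end{align*}
Let $\nu_1$, $\nu_2$ and $\nu_3=\mu_{j+1}$ be the posteriors after the answer, the first hint and the second hint. Put $\nu_0:=\mu$ and
\begin{align*}
I_i:=\E{H(\nu_{i-1})-H(\nu_i)},\qquad i=1,2,3.
\end{align*}
Denote the winner by $v^+$ and the loser by $v^-$. Both are determined by the answer. Lemma \ref{lem_answer} gives
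\begin{align*}
I_1=J(s,t),\qquad p_{v^+}(\nu_1)=1-\ell,\qquad p_{v^-}(\nu_1)=u.
\end{align*}

For the winner, we apply (\ref{jensen}) to the second hint and Lemma \ref{lem_hint} to the first, each conditionally on the preceding messages. This yields
\begin{align*}
3I_2+\E{\varphi(p_{v^+}(\nu_3))}\le 3I_2+\E{\varphi(p_{v^+}(\nu_2))}\le\psi(\ell).
\end{align*}
For the loser, we apply Lemma \ref{lem_hint} to the second hint, and (\ref{jensen}) with $f=\psi$ to the first. This yields
\begin{align*}
3I_3+\E{\varphi(p_{v^-}(\nu_3))}\le\E{\psi(p_{v^-}(\nu_2))}\le\psi(u).
\end{align*}
For every key $v\notin\{x,y\}$, inequality (\ref{jensen}) gives $\E{\varphi(p_v(\nu_3))}\le\varphi(p_v(\mu))$. Since $\{v^+,v^-\}=\{x,y\}$, adding these bounds shows that
\begin{align*}
\Phi(\mu)-\E{\Phi(\nu_3)}
&=3(I_1+I_2+I_3)+\sum_{v=1}^n\Big(\E{\varphi(p_v(\nu_3))}-\varphi(p_v(\mu))\Big)\\
&\le 3J(s,t)+\psi(\ell)+\psi(u)-\varphi(u+t)-\varphi(u+s).
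\end{align*}
By Corollary \ref{cor_fkg} and Lemma \ref{lem_key}, the right hand side is at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_end}]
Consider a run of the adversary with output $B$, and take the input provided by Lemma \ref{lem_cons}. Both $L$ and $S_k$ are initial segments of this input, so $|L\,\triangle\,S_k|=\big||L|-k\big|$. The algorithm is correct on this input. Hence, in every run,
\begin{align*}
|B\,\triangle\,L|\le m+\big||L|-k\big|.
\end{align*}
The variable $|L|$ is binomial with mean $k$ and variance at most $n/4$. It follows that $\E{|B\,\triangle\,L|}\le m+\sqrt n/2=\delta n$.

Let $\xi_v$ be the indicator of the event $\{v\in B\,\triangle\,L\}$. The set $B$ is determined by the final transcript $\Tr_T$. So, given $\Tr_T$, the vectors $\sigma$ and $\xi=(\xi_1,\ldots,\xi_n)$ determine each other. Entropy is subadditive and does not increase under conditioning, and $h$ is concave on $[0,1]$ and increasing on $[0,1/2]$. Therefore
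\begin{align*}
\E{H(\mu_T)}=H(\xi\mid\Tr_T)\le\sum_{v=1}^n h(\E{\xi_v})\le n\,h\left(\frac{\E{|B\,\triangle\,L|}}{n}\right)\le h(\delta)\,n,
\end{align*}
as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_approx}]
The first assertion follows from (\ref{main}) and Lemma \ref{lem_cons}.

For the second, let $r:=m/3$ and suppose that the algorithm always returns a key whose rank lies in $[k-r,k+r]$. Consider a leaf of its decision tree, with returned key $v$ and with partial order $\prec$ generated by the answers. Every linear extension of $\prec$ is an input that reaches this leaf. Put
\begin{align*}
B:=\{v\}\cup\{x\in[n]:x\prec v\}.
\end{align*}
Some linear extension lists the elements of $B$ first. In it, $v$ has rank $|B|$, so $|B|\ge k-r$. In an arbitrary linear extension, all elements of $B$ have rank at most $k+r$. Hence
\begin{align*}
|B\setminus S_k|\le r,\qquad |S_k\setminus B|=k-|B|+|B\setminus S_k|\le2r.
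\end{align*}
Thus $|B\,\triangle\,S_k|\le m$. The algorithm can return $B$ instead of $v$ without further comparisons, and the first assertion applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_median} and \ref{thm_rank}]
Apply the second assertion of Theorem \ref{thm_approx} with $m=0$, so that $\delta=1/(2\sqrt n)$. The bound $h(\delta)\le\delta\log(e/\delta)$ gives Theorem \ref{thm_rank}. For $k=\lceil n/2\rceil$ we have $\gamma(k/n)=9/4-\bo(n^{-2})$, which gives Theorem \ref{thm_median}.
\end{proof}

\section{Further properties of the bound}\label{sec_further}

\subsection{The origin of the constants}

Inequalities (\ref{app_fkg}) and (\ref{app_J}) in the Appendix imply that $J(s,t)\le1/2$ in every round, with equality only for $\ell=u=s=t=1/4$. If the hints are omitted and $\Phi$ is replaced by $2H$, the argument above therefore reproves the bound $2n-o(n)$ of Bent and John for the median.

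To see why $\varphi$ allows the larger coefficient $3$, suppose that $\sigma_x$ and $\sigma_y$ are independent under the posterior, each equal to $1$ with probability $p$. The answer reveals $2p(1-p)$ bits and changes the two probabilities to $p^2$ and $2p-p^2$. For $p=1/2$, the term $3H$ loses $3/2$ in expectation, while the sum of the two values of $\varphi$ falls from $3/2$ to $1$. For $p=1/4$, the term $3H$ loses $9/8$, while this sum falls from $1$ to $7/8$. In both cases the net loss is $1$, and (\ref{key}) holds with equality. Hence the right hand side of (\ref{key}) cannot be lowered. We do not claim that $9/4$ is the best constant that this adversary can force.

\subsection{Other ranks}\label{sec_ranks}

The table compares the leading constants in (\ref{bentjohn}) and in Theorem \ref{thm_rank} for $k\sim\alpha n$. The values are rounded down.
\begin{center}
\begin{tabular}{l|cccccc}
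$\alpha$ & $1/5$ & $1/4$ & $3/10$ & $1/3$ & $2/5$ & $1/2$\\ \hline
$1+h(\alpha)$ & $1.721$ & $1.811$ & $1.881$ & $1.918$ & $1.970$ & $2$\\
$\gamma(\alpha)$ & $1.765$ & $1.933$ & $2.043$ & $2.088$ & $2.162$ & $2.25$
\end{tabular}
\end{center}
The difference $\gamma-1-h$ is concave on $[1/5,3/8]$, positive at both endpoints, and increasing on $[3/8,1/2]$. By symmetry it is positive on $[1/5,4/5]$. For $\alpha$ close to $0$ or $1$, the bound (\ref{bentjohn}) remains the stronger one.

The same argument shows that $\gamma(\alpha)>2$ for $3/10\le\alpha\le7/10$. For all these ranks, the worst-case cost of every deterministic algorithm exceeds, by a linear term, the typical cost $2n$ of the FIND algorithms in \cite{SND}.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem_key}}

Denote the left hand side of (\ref{key}) by $\Delta$. Both $\Delta$ and the hypotheses are invariant under exchanging $s$ and $t$. They are also invariant under exchanging $\ell$ and $u$, because $\varphi(\ell+s)=\varphi(u+t)$ and $\varphi(\ell+t)=\varphi(u+s)$. We may therefore assume that $t\le s$ and $u\le\ell$. Put
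\begin{align*}
p:=u+t,\qquad q:=u+s,\qquad w:=s+t,\qquad d:=s-t,\qquad z:=\ell-u.
\end{align*}
Then $0\le d\le w\le1$ and $z\ge0$, and
\begin{align*}
q-p=d,\qquad p+q=1-z,\qquad 2u=1-w-z,\qquad 2\ell=1-w+z,\qquad 2t=w-d.
\end{align*}
If $w=0$, then $p=q=u\le1/2$. In this case $\psi(u)\le\varphi(u)$, so $\Delta\le\psi(\ell)\le3/4$. From now on let $w>0$.

We have $4st=w^2-d^2$ and $4\ell u=(1-w)^2-z^2$. Thus the hypothesis $st\le\ell u$ reads
\begin{align}\label{app_fkg}
2w\le1+d^2-z^2.
\end{align}
Since $h''\le-4/\ln2$, we have $h((1+r)/2)\le1-r^2/(2\ln2)$ for $0\le r\le1$. We take $r=d/w$ and use $3/(2\ln2)>2.16$ to obtain
\begin{align}\label{app_J}
3J(s,t)\le3w-2.16\,\frac{d^2}{w}\le 3w-\frac{2d^2}{w}\le 3w-2d^2.
\end{align}
As $p\le q$ and $p+q\le1$, the following four cases are exhaustive.

\medskip
{\bf Case 1: $3/8\le p\le q\le5/8$.} Here $\varphi(p)+\varphi(q)=3/2$. We use $\psi(\ell)+\psi(u)\le2(1-w)$. By (\ref{app_J}) and (\ref{app_fkg}),
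\begin{align*}
\Delta\le w+\frac12-2d^2\le1-\frac32d^2\le1.
\end{align*}

{\bf Case 2: $p\le q\le3/8$.} Here $\varphi(p)+\varphi(q)=2(1-z)$. We use $\psi(\ell)\le3/4$ and $\psi(u)\le1-w-z$. By (\ref{app_J}) and (\ref{app_fkg}),
\begin{align*}
\Delta\le2w-2d^2+z-\frac14\le\frac34+z-z^2\le1.
\end{align*}

{\bf Case 3: $p\le3/8$ and $q\ge5/8$.} Here $\varphi(p)+\varphi(q)=2-2d$. With $\psi(\ell)+\psi(u)\le2(1-w)$ and (\ref{app_J}) we get
\begin{align*}
\Delta\le w+2d-\frac{2d^2}{w}.
\end{align*}
The right hand side increases with $w$, and $w\le(1+d^2)/2$ by (\ref{app_fkg}). Hence
\begin{align*}
\Delta\le\frac{1+d^2}{2}+\frac{2d(1-d)^2}{1+d^2}
=1-\frac{1-d}{2(1+d^2)}\Big((1+d)(1+d^2)-4d(1-d)\Big).
\end{align*}
This is at most $1$, because $4d(1-d)\le1$.

\medskip
{\bf Case 4: $p\le3/8\le q\le5/8$.} Here $\varphi(p)+\varphi(q)=2u+2t+3/4$. We use $\psi(u)\le2u$ and $\psi(\ell)\le\ell+7/20$. This is the only case in which the hints are needed. By (\ref{app_J}),
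\begin{align}\label{case4}
\Delta\le3J(s,t)-2t+\ell-\frac25\le\frac1{10}+\frac32w+\frac z2+d-2.16\,\frac{d^2}{w}.
\end{align}

First let $d\le1/3$. Then $w\le5/9$ by (\ref{app_fkg}). We split $2.16=1.7+0.46$. Maximizing a quadratic in $d$ gives the first of the following inequalities, and $w\le 5/9$ gives the second:
\begin{align*}
d-1.7\,\frac{d^2}{w}\le\frac{5}{34}\,w,\qquad\qquad 0.46\,\frac{d^2}{w}\ge0.828\,d^2\ge\frac{14}{17}\,d^2.
\end{align*}
Since $3/2+5/34=28/17$, it follows from (\ref{case4}) and (\ref{app_fkg}) that
\begin{align*}
\Delta\le\frac1{10}+\frac{14}{17}\left(2w-d^2\right)+\frac z2
&\le\frac1{10}+\frac{14}{17}\left(1-z^2\right)+\frac z2\\
&\le\frac1{10}+\frac{14}{17}+\frac{17}{224}=\frac{19029}{19040}<1.
\end{align*}

Now let $1/3\le d\le1$. By (\ref{app_fkg}),
\begin{align*}
\frac32w+\frac z2\le\frac34+\frac34d^2+\left(\frac z2-\frac34z^2\right)\le\frac56+\frac34d^2,
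\qquad\qquad \frac{d^2}{w}\ge\frac{2d^2}{1+d^2}.
\end{align*}
Inserting these bounds into (\ref{case4}) gives
\begin{align*}
\Delta\le\frac{14}{15}+\frac{d}{1+d^2}\,g(d),\qquad g(d):=\left(1+\frac34d\right)\left(1+d^2\right)-4.32\,d.
\end{align*}
The polynomial $g$ is convex on $[1/3,1]$, with $g(1/3)=25/18-1.44<0$ and $g(1)=-0.82<0$. So $g$ is negative on this interval and $\Delta\le14/15$. This completes the proof. \qed

\end{document}
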